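# Huygens' principle and nonlinear tails: classification of semilinear wave systems in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all analytic systems $\Box u=F(u,\partial u)$ in three space dimensions whose small solutions obey Huygens' principle. Up to a change of the unknown, they are systems of self-dual Yang–Mills type, parametrized by quadratic pencils of Lie brackets. Every other system satisfying the null condition has an exact power-law tail for generic small data.

## I. Introduction

We study systems of semilinear wave equations
$$
\Box u=F(u,\partial u),\qquad \Box=\partial_t^2-\Delta,\qquad u(t,x)\in\mathbb R^N,\quad x\in\mathbb R^3, \tag{1}
$$
with small, smooth, compactly supported data
$$
u(0,x)=f(x),\qquad \partial_tu(0,x)=g(x). \tag{2}
$$
The function $F$ is real analytic near the origin and has no constant or linear terms. We ask which of these systems leave no tail behind the wave front.

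For linear equations this is Hadamard's problem [1]. Mathisson [2] showed that a scalar linear equation on four-dimensional Minkowski space obeys Huygens' principle only if it is a trivial transform of $\Box u=0$. Later work, including counterexamples to Hadamard's conjecture in other settings, is reviewed in [3–5].

For nonlinear equations we know of no classification. Nirenberg's equation $\Box u=\partial^\mu u\,\partial_\mu u$ has no tails, because a change of the unknown makes it linear [6]. Szpak, Bizoń, Chmaj and Rostworowski [7] obtained the tail $t^{1-p}$ of small radial solutions of $\Box u=u^p$, $p\ge3$, from the first nontrivial term of the perturbation series. Cancellations which remove the tail of that term were found in higher dimensions in [8]. Without symmetry, generically sharp rates are known for some equations with the null condition [9]. The most general result is due to Luk and Oh [10], who express the tail through limits of higher radiation fields. Whether any of these limits is nonzero is left to a case-by-case analysis.

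We solve the problem for the whole class (1). Measure the data in $H^3\times H^2$ and consider two properties.

* **Huygens' principle.** For every $T>0$ there is $\varepsilon>0$ with the following property. If two data of norm less than $\varepsilon$ agree near the sphere $\{x':|x'-x|=t\}$, where $0<t\le T$, then the two solutions agree at $(t,x)$.
* **Absence of tails.** There is $R>0$ such that for every $T>0$ all sufficiently small data supported in $|x|\le R$ give $u(t,x)=0$ for $|x|+R<t\le T$.

The first implies the second. Both are invariant under analytic changes of the unknown $u=\Psi(w)$ with $\Psi(0)=0$ and $\Psi'(0)$ invertible. Systems related in this way will be called *equivalent*.

Let $b_0,b_1,b_2$ be skew bilinear maps $\mathbb C^N\times\mathbb C^N\to\mathbb C^N$. We call the pencil $b_\zeta=b_0+\zeta b_1+\zeta^2b_2$ *admissible* if
$$
b_\zeta\ \text{ satisfies the Jacobi identity for every }\zeta\in\mathbb C, \tag{3}
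$$
$$
b_i\big(\overline{b_j(e,e')},e''\big)=0\qquad\text{for all } i,j \text{ and } e,e',e''\in\mathbb C^N. \tag{4}
$$
To each admissible pencil we attach a system $\Box u=F_b(u,\partial u)$, with $F_b=0$ for $b=0$. We prove that each of the two properties holds if and only if (1) is equivalent to one of these systems (Theorem 4).

The nonlinear analogue of Hadamard's conjecture would say that every Huygens system is equivalent to $\Box u=0$. We find that this is true for $N\le2$ and for variational systems with positive kinetic term, and false for every $N\ge3$ (Theorem 5). Under the null condition there is nothing between Huygens' principle and a generic power-law tail (Theorem 6). Quasilinear systems and variable coefficients are not treated.

Several ingredients come from the theory of self-dual fields. Our construction adapts the Lax pair of Ward and Belavin–Zakharov [11] to a bracket depending on the spectral parameter. Pencils of brackets were used for two-dimensional models in [12]. Transport along the generators of a light cone goes back to Newman and Sparling [13]. The vanishing of self-dual tree amplitudes is well known [14], as is the appearance of the Jacobi identity in four-particle consistency conditions [15]. The link between such amplitudes and tails is Lemma 3 below.

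Section II constructs the systems $F_b$ and proves Huygens' principle for them. Section III shows that there are no others, and Section IV treats generic tails. Four lemmas are proved in the Appendix.

### Notation

We write $y=(t,x)$, $r=|x|$ and $\langle a\rangle=1+|a|$. The Minkowski product of covectors, with signature $(+,-,-,-)$ and extended complex bilinearly, is $k\cdot l$. We denote by $\Box^{-1}S$ the solution of $\Box v=S$ with zero data at $t=0$. For radial sources
$$
\Box^{-1}S(t,r)=\frac1{2r}\int_0^td\tau\int_{|t-r-\tau|}^{t+r-\tau}\rho\,S(\tau,\rho)\,d\rho. \tag{5}
$$

Let $\mathcal D_R$ be the space of smooth data supported in $r\le R$, with the $C^\infty$ topology, and let $\mathcal D_R(\varepsilon)$ be the subset of norm less than $\varepsilon$. Let $\mathcal W_R$ be the space of complex scalar free waves with smooth data supported in $r\le R$. We use the standard local theory: on a fixed time interval, small data give a unique smooth solution, which is small in $C^1$ and depends smoothly on parameters.

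A function *decays rapidly* if, for each fixed $x$, it is $O(t^{-q})$ for all $q$ as $t\to\infty$. A polynomial $\sigma=\sum c_\alpha k_1^{\alpha_1}\cdots k_n^{\alpha_n}$ in $n$ covectors is the *symbol* of the operator
$$
\sigma[\phi_1,\dots,\phi_n]=\sum c_\alpha\,\partial^{\alpha_1}\phi_1\cdots\partial^{\alpha_n}\phi_n .
$$
We call $\sigma$ *silent* if, for some $R>0$, the function $\Box^{-1}\sigma[\phi_1,\dots,\phi_n]$ decays rapidly for all $\phi_j\in\mathcal W_R$. For vector-valued symbols this is meant componentwise.

The *null condition* [6, 16] says that the quadratic part of $F$ is a linear combination of the forms
$$
Q_0(u^a,u^b)=\partial^\mu u^a\partial_\mu u^b,\qquad Q_{\mu\nu}(u^a,u^b)=\partial_\mu u^a\partial_\nu u^b-\partial_\nu u^a\partial_\mu u^b .
$$

We use the complex vector fields
$$
X_0=\partial_t+\partial_3,\quad X_1=\partial_1+i\partial_2,\quad Y_0=\partial_1-i\partial_2,\quad Y_1=\partial_t-\partial_3,
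$$
$$
L=X_0+\zeta X_1,\qquad M=Y_0+\zeta Y_1,
$$
so that $\Box=X_0Y_1-Y_0X_1$. For any pencil put
$$
Q_b(u)=b_0(X_1u,Y_1u)-\tfrac12b_1(X_0u,Y_1u)-\tfrac12b_1(X_1u,Y_0u)+b_2(X_0u,Y_0u). \tag{6}
$$
For real $u$ write $2\operatorname{Re}Q_b(u)=\frac12B(u,u)$ with $B$ symmetric and bilinear. The symbol of $(\phi_1,\phi_2)\mapsto B(e_1\phi_1,e_2\phi_2)$ is $\beta(k_1,k_2)(e_1,e_2)$, where
$$
\beta=b_0\,X_1\wedge Y_1-\tfrac12b_1\,(X_0\wedge Y_1+X_1\wedge Y_0)+b_2\,X_0\wedge Y_0+\text{complex conjugate}.
$$
The three displayed bivectors and their conjugates form a basis. Hence every real $\mathbb R^N$-valued combination of the forms $Q_{\mu\nu}$ equals $2\operatorname{Re}Q_b$ for exactly one pencil $b$.

The covectors annihilating $L$ and $M$ form a totally null plane $\Pi_\zeta$. Listing the values on $X_0,X_1,Y_0,Y_1$, its elements are
$$
\kappa(\zeta;a,c)=(-\zeta a,\ a,\ -\zeta c,\ c).
$$
The three conjugate bivectors vanish on $\Pi_\zeta$, and direct substitution gives
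$$
\begin{aligned}
\beta\big(\kappa(\zeta;a,c),\kappa(\zeta;a',c')\big)&=(ac'-a'c)\,b_\zeta,\\
2\,\kappa(\zeta;a,c)\cdot\kappa(\zeta';a',c')&=(\zeta'-\zeta)(ac'-a'c).
\end{aligned} \tag{7}
$$

## II. Self-dual case

### A. Zero-curvature equations

Let $b$ satisfy (3). For $\zeta\ne0$ we give $\mathbb C^N$ the Lie bracket
$$
[e,e']=-\zeta^{-1}b_\zeta(e,e'),
$$
and for $U\in\mathbb C^N$ we set
$$
E=e^{-\operatorname{ad}U},\qquad \Theta=\sum_{j\ge0}\frac{(-\operatorname{ad}U)^j}{(j+1)!}.
$$
Let $U$ be a function and $\theta=\Theta\,dU$. For fixed $\zeta$, take a Lie group with this bracket and put $J=\exp U$. Then $E=\operatorname{Ad}J^{-1}$ and $\theta=J^{-1}dJ$. Thus $E$ is an automorphism, and for commuting vector fields $Z,Z'$
$$
ZE=-\operatorname{ad}\theta(Z)\,E,\qquad Z\theta(Z')-Z'\theta(Z)+[\theta(Z),\theta(Z')]=0. \tag{8}
$$

Let $\mathcal A$ be the Banach space of absolutely convergent $\mathbb C^N$-valued Fourier series on $|\zeta|=1$. Let $\mathcal A_+$ consist of the series with powers $\zeta^j$, $j\ge1$, and $\mathcal A_-$ of those with $j\le0$. For small $|U|$ the map
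$$
\mathcal A_+\oplus\mathcal A_-\to\mathcal A,\qquad (A^+,A^-)\mapsto A^+-EA^- \tag{9}
$$
is invertible by a Neumann series, analytically in $U$. We may therefore define $A^\pm(L),A^\pm(M)\in\mathcal A_\pm$ by
$$
A^+(Z)=EA^-(Z)+\theta(Z),\qquad Z=L,M. \tag{10}
$$
We extend $A^\pm$ linearly to the span of $L$ and $M$. As functions of $\zeta$, the series in $\mathcal A_+$ extend holomorphically inside the unit circle and those in $\mathcal A_-$ outside. Put
$$
D_Z^\pm=Z+\operatorname{ad}A^\pm(Z),\qquad
\Phi^\pm=LA^\pm(M)-MA^\pm(L)+[A^\pm(L),A^\pm(M)].
$$
Equation (10) is a gauge transformation, so by (8)
$$
D_Z^+E=ED_Z^-,\qquad \Phi^+=E\Phi^-\qquad\text{on }|\zeta|=1. \tag{11}
$$

Let $a_L,a_M$ be the coefficients of $\zeta^1$ in $A^+(L),A^+(M)$. Our field equation is the vanishing of the coefficient of $\zeta^1$ in $\Phi^+$:
$$
X_0a_M-Y_0a_L-b_0(a_L,a_M)=0. \tag{12}
$$

**Theorem 1.** *For small $|U|$, equation (12) is a system*
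$$
\Box U=F_b^+(U,\partial U) \tag{13}
$$
*with $F_b^+$ holomorphic and with quadratic part $Q_b$. The part of degree $n$ of $F_b^+$ is a sum of iterated products of $U$ and its first derivatives, formed with $n-1$ of the maps $b_j$. Every solution satisfies $\Phi^+=\Phi^-=0$.*

*Proof.* Consider $A^+-EA^-=\Theta(p_0+\zeta p_1)$ with $p_0,p_1\in\mathbb C^N$. At order zero in $U$ we have $A^+=\zeta p_1$ and $A^-=-p_0$. The first-order terms satisfy
$$
A^+_{(1)}-A^-_{(1)}=\tfrac12[U,p_0-\zeta p_1].
$$
So the coefficient of $\zeta^1$ in $A^+$ is
$$
\alpha_0(U)p_0+\alpha_1(U)p_1=p_1-\tfrac12b_2(U,p_0)+\tfrac12b_1(U,p_1)+O(|U|^2|p|).
$$
Insert $a_L=\alpha_0X_0U+\alpha_1X_1U$ and $a_M=\alpha_0Y_0U+\alpha_1Y_1U$ into (12). The second derivatives add up to $\alpha_1(U)\Box U$. The other terms are quadratic in $\partial U$ and equal $-Q_b(U)$ to leading order. Multiplying by $\alpha_1^{-1}$ gives (13). All the series involved are built from the maps $b_j$, which gives the second assertion.

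The bracket contains only the powers $\zeta^{-1},\zeta^0,\zeta^1$. Hence $\Phi^+$ contains only powers $\ge1$, and $\Phi^-$ only powers $\le1$. If (12) holds, then $\zeta^{-1}\Phi^\pm\in\mathcal A_\pm$. By (11) this pair lies in the kernel of (9), so it vanishes. ∎

For an admissible pencil we define the real system
$$
\Box u=F_b(u,\partial u):=2\operatorname{Re}F_b^+(u,\partial u). \tag{14}
$$

### B. Huygens' principle

**Theorem 2.** *For every admissible pencil, the system (14) obeys Huygens' principle.*

*Proof.* We first treat the complex system (13). Fix $y_0=(t_0,x_0)$ with $0<t_0\le T$. Take two small data which agree near the sphere $\Sigma=\{t=0,\ |x-x_0|=t_0\}$, and join them by a segment. Let $U^\lambda$ be the corresponding solutions and let a dot denote $\partial_\lambda$. By finite speed of propagation, $\dot U$ and $\dot A^\pm$ vanish in a spacetime neighbourhood of $\Sigma$. We must show that $\dot U(y_0)=0$.

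Put $\psi=\Theta\dot U$. Differentiating (10) in $\lambda$ and using (8), we get
$$
\dot A^+(Z)=E\dot A^-(Z)+D_Z^+\psi\qquad\text{on }|\zeta|=1. \tag{15}
$$
The vector
$$
\ell=\frac{L+\bar\zeta M}{1+|\zeta|^2}
$$
is real and null, with time component $1$. Thus $y(s,\zeta)=y_0-s\ell$, $0\le s\le t_0$, parametrizes the light cone from $y_0$ down to $\Sigma$. Along each generator solve the linear ordinary differential equations
$$
D_\ell^\pm\chi^\pm=\dot A^\pm(\ell),\qquad \chi^\pm|_{s=t_0}=0,
$$
with $|\zeta|\le1$ for $\chi^+$ and $|\zeta|\ge1$ for $\chi^-$. For $|\zeta|=1$, (11) and (15) give $D_\ell^+(\chi^+-E\chi^--\psi)=0$. The expression in parentheses vanishes at $s=t_0$, and hence also at the vertex:
$$
\Theta\,\dot U(y_0)=\chi^+(0,\zeta)-E\chi^-(0,\zeta),\qquad |\zeta|=1. \tag{16}
$$

We claim that $\chi^+(0,\zeta)$ is holomorphic in the unit disc. Write $y(s,\zeta)=y_0+\mu L+\nu M$, where $\mu=-s/(1+|\zeta|^2)$ and $\nu=\bar\zeta\mu$. At the point $y(s,\zeta)$ put
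$$
G=\mu_sA^+(L)+\nu_sA^+(M),\qquad G'=\mu_{\bar\zeta}A^+(L)+\nu_{\bar\zeta}A^+(M),
$$
where subscripts denote derivatives. Define $\nabla=\partial_s+\operatorname{ad}G$ and $\nabla'=\partial_{\bar\zeta}+\operatorname{ad}G'$. Both operators are smooth at $\zeta=0$, where the zero of $A^+$ cancels the pole of the bracket. Since $L$, $M$, $A^+$ and the bracket are holomorphic in $\zeta$, the chain rule gives
$$
\partial_sG'-\partial_{\bar\zeta}G+[G,G']=(\mu_s\nu_{\bar\zeta}-\nu_s\mu_{\bar\zeta})\,\Phi^+=0 .
$$
So $\nabla$ and $\nabla'$ commute. Differentiating the same identity in $\lambda$ gives $\nabla\dot G'=\nabla'\dot G$. The equation for $\chi^+$ reads $\nabla\chi^+=\dot G$, and therefore
$$
\nabla(\nabla'\chi^+-\dot G')=0 .
$$
Both $\chi^+$ and $\dot G'$ vanish near $s=t_0$, so $\nabla'\chi^+=\dot G'$ for all $s$. At $s=0$ we have $G'=\dot G'=0$, and the claim follows. Moreover, $\chi^+(0,\cdot)$ is continuous on the closed disc and vanishes at $\zeta=0$, because $\dot A^+$ does.

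For $\chi^-$ use the coordinate $w=1/\zeta$ and the frame $L'=wL$, $M'=wM$. Then $\ell=(\bar wL'+M')/(1+|w|^2)$. The functions $A^-(L')$ and $A^-(M')$ vanish at $w=0$, where the bracket has at most a simple pole. The same argument shows that $\chi^-(0,\cdot)$ is holomorphic outside the circle, continuous up to it, and zero at infinity.

Now rewrite (16) as
$$
\dot U-\chi^++\chi^-=(1-\Theta)\dot U+(1-E)\chi^- .
$$
The three terms on the left are orthogonal in $L^2$ of the circle. For small $|U|$ the operators $1-\Theta$ and $1-E$ have norm at most $\frac12$. Thus $\|\dot U\|^2+\|\chi^-\|^2\le\frac14(\|\dot U\|+\|\chi^-\|)^2$, which forces $\dot U(y_0)=0$. This proves Huygens' principle for (13).

We pass to the real system. Let $\mathcal I$ be the span of the values of the $b_j$, and let $\mathcal K=\{e:b_j(e,\cdot)=0\text{ for all }j\}$. Condition (4) says that $\overline{\mathcal I}\subset\mathcal K$. By Theorem 1, $F_b^+$ takes values in $\mathcal I$ and depends on its arguments only modulo $\mathcal K$.

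Given small real data, let $U$ solve (13) and let $\phi$ be the free wave, both with these data. Then $U-\phi$ takes values in $\mathcal I$. The real function
$$
u=U+\bar U-\phi
$$
has the same data, and $u-U=\overline{U-\phi}$ takes values in $\mathcal K$. Hence $F_b^+(u,\partial u)=F_b^+(U,\partial U)$, and $u$ solves (14). Since $U$ and $\phi$ obey Huygens' principle, so does $u$. ∎

For a first example, take $N=3$ and $b_j(e,e')=c_j(e^1e'^2-e^2e'^1)(0,0,1)$. All double products vanish, so the pencil is admissible and $F_b=2\operatorname{Re}Q_b$. Suitable constants $c_j$ give
$$
\Box u^1=\Box u^2=0,\qquad \Box u^3=Q_{\mu\nu}(u^1,u^2). \tag{17}
$$
By Theorem 2 and bilinearity,
$$
\Box^{-1}Q_{\mu\nu}(\phi_1,\phi_2)=0\quad\text{for }t>r+R,\qquad \phi_1,\phi_2\in\mathcal W_R. \tag{18}
$$

For examples which are not triangular, regard a complex Lie algebra $\mathfrak g$ as $\mathbb R^N$, so that $\mathbb C^N=\mathfrak g\oplus\bar{\mathfrak g}$. Any pencil of Lie brackets on the first summand, extended by zero, is admissible. The pencils $[\,,]_{\mathfrak g}$ and $\zeta[\,,]_{\mathfrak g}$ give, respectively,
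$$
\Box u=[X_1u,Y_1u]_{\mathfrak g}\qquad\text{and}\qquad X_0(J^{-1}Y_1J)=Y_0(J^{-1}X_1J),\quad J=e^{-u}.
$$
These are the Leznov–Mukhtarov–Parkes and Yang forms of the self-dual Yang–Mills equations [17].

## III. General case

### A. Perturbation series

Let $F(u,p)$ now be arbitrary. In particular, the null condition is not assumed. We first fix the freedom of changing the unknown. With $\eta_{\mu\nu}$ the Minkowski metric, define the symmetric bilinear map
$$
\Gamma_F(u)=\tfrac18\,\eta_{\mu\nu}\,\partial_{p_\mu}\partial_{p_\nu}F(u,0).
$$
If $F=\Gamma(u)(p^\mu,p_\mu)$ with $\Gamma$ symmetric, then $\Gamma_F=\Gamma$. We call $F$ *normalized* if $\Gamma_F(u)(u,u)\equiv0$.

The substitution $u=\Psi(w)$ replaces $F$ by
$$
\tilde F(w,p)=\Psi'(w)^{-1}\big[F(\Psi(w),\Psi'(w)p)-\Psi''(w)(p^\mu,p_\mu)\big]. \tag{19}
$$
Choose $\Psi(w)=\gamma(1)$, where $\gamma''=\Gamma_F(\gamma)(\gamma',\gamma')$, $\gamma(0)=0$ and $\gamma'(0)=w$. Then $\Psi$ is analytic, $\Psi'(0)=1$ and $\gamma(s)=\Psi(sw)$. The equation for $\gamma$ at $s=1$ says that $\tilde F$ is normalized. So every system can be normalized, and this changes its quadratic part only by $Q_0$ terms. We write $\hat F_b$ for the normalization of $F_b$. Its quadratic part is $2\operatorname{Re}Q_b$.

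For the data $\lambda(f,g)$, let $\sum_{n\ge1}\lambda^nu_n$ be the Taylor series of the solution in $\lambda$. Write $F_n(\phi)$ for the part of $F$ of degree $n$, evaluated at $(\phi,\partial\phi)$. Then $u_1$ is the free wave with data $(f,g)$, and
$$
u_n=\Box^{-1}\big(F_n(u_1)+\text{terms formed from }F_2,\dots,F_{n-1}\text{ and }u_1,\dots,u_{n-1}\big). \tag{20}
$$
Each $u_n$ is defined for all times.

**Theorem 3.** *Let $F$ be normalized. Suppose that, for some $R>0$, every $u_n$ decays rapidly for all data in $\mathcal D_R$. Then $F=\hat F_b$ for an admissible pencil $b$.*

*Proof.* We polarize the hypothesis by taking $u_1=\sum_j\lambda_je_j\phi_j$ and extracting the coefficient of $\lambda_1\cdots\lambda_n$ in $u_n$. By multilinearity, the result decays rapidly for all $e_j\in\mathbb C^N$ and $\phi_j\in\mathcal W_R$.

*Second order.* The symbol of the polarization of $F_2$ is silent. By Lemma 2 it is bilinear in $(k_1,k_2)$ and vanishes when $k_1=k_2$ is null. Its part symmetric in $k_1,k_2$ is therefore a multiple of $k_1\cdot k_2$, namely $2(k_1\cdot k_2)\Gamma_F(0)(e_1,e_2)$. This is zero because $F$ is normalized. Hence $F_2=2\operatorname{Re}Q_b$ for a unique pencil $b$.

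*Third order.* The polarization of $u_3$ is
$$
\Box^{-1}\Big(\sum_{\rm cyc}B\big(\Box^{-1}B(e_1\phi_1,e_2\phi_2),e_3\phi_3\big)+C[\phi_1,\phi_2,\phi_3]\Big), \tag{21}
$$
where the polynomial $C$ comes from $F_3$. We may replace the $\phi_j$ by their derivatives and form linear combinations without losing rapid decay. We do this according to the polynomial $s_{12}s_{23}s_{31}$, where $s_{ij}=2k_i\cdot k_j$.

For free waves, the factor $s_{12}$ turns $v=B(e_1\phi_1,e_2\phi_2)$ into $\Box v$. Now $\Box^{-1}\Box v$ differs from $v$ by a free wave with components in $\mathcal W_R$. By (18), this free wave contributes nothing to (21) for $t>r+R$. The same holds for the other two cyclic terms. Hence the polynomial $s_{12}s_{23}s_{31}\mathcal M$ is silent, where
$$
\mathcal M=\sum_{\rm cyc}\frac{\beta(k_1+k_2,k_3)\big(\beta(k_1,k_2)(e_1,e_2),e_3\big)}{s_{12}}+C(k_1,k_2,k_3).
$$
Lemma 3 gives
$$
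\mathcal M=0\quad\text{for complex null }k_j\text{ with }\ s_{12}+s_{23}+s_{31}=0,\quad s_{12}s_{23}s_{31}\ne0. \tag{22}
$$

To obtain (3), take
$$
k_1=\kappa(\zeta;1,0),\qquad k_2=\kappa(\zeta+\delta;0,1),\qquad k_3=\kappa(\zeta+2\delta;-3,-2).
$$
By (7), $(s_{12},s_{23},s_{31})=(\delta,3\delta,-4\delta)$. At $\delta=0$ the three numerators in $\mathcal M$ are the three cyclic double products of $b_\zeta$, multiplied by $1$, $3$ and $-4$ respectively. Hence
$$
0=\lim_{\delta\to0}\delta\,\mathcal M=\sum_{\rm cyc}b_\zeta\big(b_\zeta(e_1,e_2),e_3\big).
$$

To obtain (4), fix $\zeta,\zeta'\in\mathbb C$. The planes $\Pi_\zeta$ and $\overline{\Pi_{\zeta'}}$ meet in the line spanned by $l=\kappa(\zeta;-\bar\zeta',1)$. Choose $k_1\in\Pi_\zeta$ and $k_3\in\overline{\Pi_{\zeta'}}$ off this line, and put $k_2=l-k_1$. Then $s_{12}=0$ and $s_{31}=-s_{23}$. Also $s_{31}\neq0$, since otherwise $k_1,l,k_3$ would span a totally null space of dimension three.

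Move $k_2$ slightly along the complex null cone so that $s_{12}\ne0$. Because $k_3$ and $l$ are independent, the implicit function theorem lets us move $k_3$ so that it stays null and $s_{12}+s_{23}+s_{31}=0$. Multiplying (22) by $s_{12}$ and passing to the limit gives
$$
\beta(l,k_3)\big(\beta(k_1,l)(e_1,e_2),e_3\big)=0 .
$$
Since $\beta$ is real, complex conjugation and (7) turn this into $b_{\zeta'}\big(\overline{b_\zeta(e_1,e_2)},\bar e_3\big)=0$. As $\zeta$ and $\zeta'$ are arbitrary, (4) holds. So $b$ is admissible.

*Higher orders.* Suppose that $F\ne\hat F_b$, and let $H$ be the lowest nonzero homogeneous part of $F-\hat F_b$. Its degree is $n\ge3$. By (20), the $n$-th coefficients of the two perturbation series differ by $\Box^{-1}H(u_1)$. By Theorem 2, all coefficients of the series for $\hat F_b$ vanish for $t>r+R$. So the symbol of the polarization of $H$ is silent.

This symbol is affine in each $k_j$. By Lemma 4 it equals
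$$
c(e_1,\dots,e_n)\sum_{i\ne j}k_i\cdot k_j ,
$$
where $c$ is necessarily symmetric and multilinear. This means that $H=V''(u)(p^\mu,p_\mu)$ with $V(u)=c(u,\dots,u)/n!$. Both $F$ and $\hat F_b$ are normalized, so
$$
0=\Gamma_H(u)(u,u)=V''(u)(u,u)=n(n-1)V(u).
$$
Hence $H=0$, a contradiction. ∎

### B. Classification

**Theorem 4.** *For the system (1) the following are equivalent:*

1. *it obeys Huygens' principle;*
2. *it has no tails;*
3. *it is equivalent to (14) for an admissible pencil $b$.*

*Two admissible pencils give equivalent systems if and only if they are related by an element of $GL(N,\mathbb R)$.*

*Proof.* Theorem 2 gives $3\Rightarrow1$, and comparison with the zero solution gives $1\Rightarrow2$. Assume 2 and normalize $F$. At any point with $t>r+R$, the solution with data $\lambda(f,g)\in\mathcal D_R$ vanishes for all small $\lambda$. So every $u_n$ vanishes there, and Theorem 3 gives 3.

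By (19), an equivalence transforms the $Q_{\mu\nu}$ terms of the quadratic part, and hence $b$, by the linear map $\Psi'(0)$. Conversely, the construction of $F_b$ commutes with real linear changes of the unknown. ∎

We call (1) *variational with positive kinetic term* if $h(u)(\Box u-F)$ is the Euler–Lagrange expression of a smooth Lagrangian $\mathcal L(u,\partial u)$, where $h$ is a smooth matrix function and $h(0)$ is symmetric and positive definite.

**Theorem 5.** *A system (1) obeying Huygens' principle is equivalent to $\Box u=0$ if $N\le2$, or if it is variational with positive kinetic term. For every $N\ge3$ there are systems which obey Huygens' principle and are not equivalent to $\Box u=0$.*

*Proof.* By Theorem 4, the quadratic part of $F$ is $2\operatorname{Re}Q_b$ plus $Q_0$ terms, with $b$ admissible. We must show that $b=0$. For $N=1$ this follows from skew symmetry. For $N=2$ a nonzero pencil has $\mathcal K=0$, which contradicts $0\neq\overline{\mathcal I}\subset\mathcal K$.

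In the variational case, let $(\cdot,\cdot)$ be the complex bilinear form defined by $h(0)$. The third variation of the action at $u=0$ is symmetric. Its symbol, restricted to $k_1+k_2+k_3=0$, is therefore invariant under permutations of the pairs $(k_j,e_j)$. This polynomial identity also holds for complex $k_j$.

Take all $k_j$ in $\Pi_\zeta$. The terms containing $\Box u$ or $Q_0$ drop out, and $k_1\wedge k_2=k_2\wedge k_3=k_3\wedge k_1$. By (7), $(e_3,b_\zeta(e_1,e_2))$ is cyclically symmetric. For $e=b_\zeta(e_1,e_2)$, condition (4) now gives
$$
(\bar e,e)=\big(e_2,b_\zeta(\bar e,e_1)\big)=0 ,
$$
so $e=0$.

For the last assertion, add $N-3$ free equations to (17). ∎

Wave maps, for instance, have $b=0$. Small wave maps into an analytic target therefore obey Huygens' principle exactly when the target is flat near the base point.

## IV. Case with the null condition

### A. Expansion at late times

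Assume the null condition and fix $R>0$. By Lemma 1 there is $\varepsilon>0$ such that all data in $\mathcal D_R(\varepsilon)$ give global solutions, with asymptotic expansions
$$
u(t,x)\sim\sum_{m\ge2}c_m(x;f,g)\,t^{-m},\qquad t\to\infty. \tag{23}
$$
Each $c_m$ is a polynomial in $x$. Its coefficients are continuous on $\mathcal D_R(\varepsilon)$ and real analytic along segments in that set.

### B. Optimal decay estimate

**Theorem 6.** *With $F$, $R$ and $\varepsilon$ as above, exactly one of the following holds.*

1. *The system is equivalent to (14) for an admissible pencil, and all solutions with data in $\mathcal D_R(\varepsilon)$ vanish for $t>r+R$.*
2. *There is an integer $m\ge2$ such that all solutions with data in $\mathcal D_R(\varepsilon)$ satisfy*
$$
u(t,x)=c_m(x;f,g)\,t^{-m}+O(t^{-m-1}),
$$
*locally uniformly in $x$, and the polynomial $c_m$ is nonzero for an open dense set of data. For these data, $t^m\sup_{|x|\le1}|u(t,x)|$ has a finite positive limit.*

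*Proof.* Suppose that some $c_m$ is not identically zero on $\mathcal D_R(\varepsilon)$, and take the least such $m$. The set of data with $c_m\ne0$ is open by continuity. Join any datum by a segment to a point of this set. By analyticity, $c_m$ vanishes at only finitely many points of the segment. So the set is dense, and 2 holds.

Otherwise all solutions with data in $\mathcal D_R(\varepsilon)$ decay rapidly. The normalized system also satisfies the null condition, and its solutions with sufficiently small data in $\mathcal D_R$ also decay rapidly. For its solution with data $\lambda(f,g)$, the function $W$ of Lemma 1 is then flat at the origin for all small $\lambda$. The $\lambda$-derivatives of $W$ are flat as well, so every $u_n$ decays rapidly. By Theorem 3 the system is equivalent to (14).

Finally, return to the original unknown, and fix $(f,g)\in\mathcal D_R(\varepsilon)$ and a point with $t>r+R$. The value at this point of the solution with data $\lambda(f,g)$ is analytic in $\lambda\in[0,1]$. By Theorem 2 it vanishes for small $\lambda$, and hence for $\lambda=1$. So 1 holds. ∎

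The theorem does not compute $m$, which depends on the system. It shows that cancellations can remove all orders of the tail, for all small data, only for the systems of Section II.

## Appendix: Lemmas

We say that $u$ is *regular at infinity* if, for large $t-r$,
$$
u=\frac{W(z)}{t^2-r^2},\qquad z=\frac{(t,x)}{t^2-r^2},
$$
with $W$ smooth near $z=0$. We call $W$ *flat* if its Taylor series at $0$ vanishes.

**Lemma 1.**

*(a) A function regular at infinity has an expansion (23), locally uniformly in $x$. Each $c_m$ is a polynomial depending linearly on finitely many Taylor coefficients of $W$. The function decays rapidly if and only if $W$ is flat. In that case $|u|\le C_q(t+r)^{-1}(t-r)^{-q}$ for all $q$ and large $t-r$.*

*(b) Under the null condition, for each $R$ there is $\varepsilon>0$ such that solutions with data in $\mathcal D_R(\varepsilon)$ are global, uniformly small and regular at infinity. The values of $u$, and the function $W$ in every $C^k$ norm, depend continuously on the data and analytically along segments.*

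*(c) Let $n\ge3$ and let $\phi_1,\dots,\phi_n$ be free waves with Schwartz data. Then $\Box^{-1}\sigma[\phi_1,\dots,\phi_n]$ is regular at infinity for every polynomial $\sigma$. The Taylor coefficients of $W$ depend continuously on the data.*

*Proof.* (a) For fixed $x$ we have $z^0=t^{-1}(1+O(t^{-2}))$ and $z^j=x^jt^{-2}(1+O(t^{-2}))$. Taylor's formula gives the expansion. Assign weight $1$ to $z^0$ and weight $2$ to each $z^j$. If $W$ is not flat, let $W_*$ be the part of its Taylor series of lowest weight $d$. Then $c_{d+2}(x)=W_*(1,x)$ is a nonzero polynomial. If $W$ is flat, the bound follows from $|z|\le2/(t-r)$.

(b) We use Christodoulou's conformal method [16]; see also [18, §6.7]. The Penrose map, given by $t\pm r=\tan\frac12(\tau\pm\varrho)$, embeds Minkowski space into the part $|\tau|<\pi$ of the cylinder $\mathbb R\times S^3$. Its conformal factor is $\Omega=\cos\tau+\cos\varrho$, and
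$$
\Box(\Omega w)=\Omega^3(\Box_{\rm cyl}+1)w .
$$
The fact we quote is that, under the null condition, $\Omega^{-3}F(\Omega w,\partial(\Omega w))$ extends to a smooth function of the point of the cylinder and of $(w,dw)$. The extension is analytic in $(w,dw)$ near zero and vanishes there to second order.

Thus $w=u/\Omega$ solves a semilinear wave equation on the compact region $|\tau|\le2\pi$. For complex data that are small in $H^3\times H^2$, the Picard iteration converges there. By the Moser and Gronwall inequalities, the iterates are bounded in each $H^k$, locally uniformly in the smooth data. By interpolation they converge in each $H^k$, so $w$ depends holomorphically on the data in every $C^k$ norm.

Near the point $\tau=\pi$, $\varrho=0$, the functions $z^\mu$ are smooth coordinates, because $z^0\pm|\vec z\,|=\tan\frac12(\pi-\tau\pm\varrho)$. The function $(t^2-r^2)\Omega$ is smooth and positive there. Take $W=(t^2-r^2)\Omega w$.

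(c) Derivatives of the $\phi_j$ are again free waves with Schwartz data, so we may take $\sigma=1$. Schwartz data give smooth data on $S^3$, with continuous dependence. Hence $\phi_j=\Omega w_j$ with $w_j$ smooth on the cylinder. The function in question is $\Omega w$, where $w$ has zero data and solves $(\Box_{\rm cyl}+1)w=\Omega^{n-3}w_1\cdots w_n$. The source is smooth, and the assertion follows. ∎

**Lemma 2.** *Silent polynomials form an ideal which is invariant under spatial rotations. The homogeneous parts of a silent polynomial are silent, and their defining property holds for every $R$. If $\sigma(k_1,k_2)$ is silent and affine in each argument, then it is bilinear and $\sigma(k,k)=0$ for null $k$.*

*Proof.* The first statement holds because $\mathcal W_R$ is invariant under differentiation and rotations.

Let $\sigma_d$ be the homogeneous parts of $\sigma$. For $\phi_j\in\mathcal W_{R'}$, with $R'$ arbitrary, put $\phi_j^\rho(y)=\phi_j(y/\rho)$. Then
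$$
\Box^{-1}\sigma[\phi^\rho_1,\dots,\phi^\rho_n](\rho y)=\sum_d\rho^{2-d}\,\Box^{-1}\sigma_d[\phi_1,\dots,\phi_n](y).
$$
The left side decays rapidly for all small $\rho$. By Vandermonde's argument, so does each term on the right.

Now let $n=2$. We test with the radial waves
$$
\phi_j=\frac{h_j(t-r)-h_j(t+r)}r,\qquad h_j\in C_c^\infty(-R,R).
$$
At late times $\partial^\alpha\phi_j=r^{-1}k^\alpha h_j^{(|\alpha|)}(t-r)+O(r^{-2})$, where $k=(1,-\omega)$ and $\omega=x/r$, and the support lies in $|t-r|\le R$. For any source,
$$
\Box^{-1}S(t,0)=\frac1{4\pi}\int_0^t\!\int_{S^2}S(t-r,r\omega)\,r\,d\omega\,dr .
$$
If $\tilde\sigma$ is homogeneous of degree $d$, the substitution $s=t-2r$ and integration by parts give
$$
\lim_{t\to\infty}t\,\Box^{-1}\tilde\sigma[\phi_1,\phi_2](t,0)=\frac1{4\pi}\int_{S^2}\tilde\sigma(k,-k)\,d\omega\int h_1^{(d)}h_2\,ds .
$$
Apply this to a homogeneous part of $\sigma$ multiplied by an arbitrary monomial in $k_1$. Polynomials are dense on $S^2$, so $\sigma_d(k,-k)=0$ for all null $k$ and $d=0,1,2$. Thus $\sigma_0=0$, $\sigma_2$ has the stated property, and $\sigma_1=c^\mu(k_1+k_2)_\mu$ for some vector $c$.

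It remains to show that $c=0$. Take $h_1=h_2=h$ real and nonzero. We evaluate (5) in null coordinates, as is done in [7] for higher powers. For $t>r+R$,
$$
\Box^{-1}(\phi_1^2)=\frac1{2r}\int h(s)^2\log\frac{t+r-s}{t-r-s}\,ds=\int h(s)^2\Big(\frac1{t-s}+\frac{r^2}{3(t-s)^3}+\dots\Big)ds .
$$
In this region $\Box^{-1}\sigma_1[\phi_1,\phi_1]=c^\mu\partial_\mu\Box^{-1}(\phi_1^2)$, since the difference of the two sides belongs to $\mathcal W_R$. The coefficient of $t^{-2}$ is $-c^0\int h^2$, so $c^0=0$. The coefficient of $t^{-3}$ is then $\frac23\sum_jc^jx^j\int h^2$, so $c=0$. ∎

**Lemma 3.** *Let $n\ge3$ and let $\sigma$ be silent. Then $\sigma(k_1,\dots,k_n)=0$ whenever the complex covectors $k_1,\dots,k_n$ and $K=k_1+\dots+k_n$ are null and $P=k_1+\dots+k_{n-1}$ is not null.*

*Proof.* *Step 1: integrals over null planes.* Let the $\phi_j$ be free waves with Schwartz data and put $S=\sigma[\phi_1,\dots,\phi_n]$. We claim that
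$$
I(s):=\int_{\mathbb R^3}S(s+x^3,x)\,dx=O(s^{-q})\qquad\text{for all }q,\text{ as }s\to+\infty. \tag{24}
$$
For compactly supported data, the function $W$ of $\Box^{-1}S$ is flat by Lemmas 2 and 1(a). By density and Lemma 1(c), it is flat for Schwartz data too. So $r\,\Box^{-1}S(s+r,0,0,r)=O(s^{-q})$, uniformly in $r$.

The standard decay of free waves gives
$$
|S|\le C_q\langle r\rangle^{-3}\langle|t|-r\rangle^{-q}\qquad\text{for all }q. \tag{25}
$$
Split $S$ into its parts in $|x|\le\rho$ and $|x|>\rho$. By (5), (25) and positivity of the retarded kernel, the second part contributes at most $C/\rho$ to $r\,\Box^{-1}S$. For the first part we can let $r\to\infty$ directly in the retarded integral. Then letting $\rho\to\infty$ gives
$$
\lim_{r\to\infty}r\,\Box^{-1}S(s+r,0,0,r)=\frac1{4\pi}\int_{s+x^3>0}S(s+x^3,x)\,dx .
$$
The integrals converge because $\int\langle x\rangle^{-3}\langle|x|\pm x^3\rangle^{-2}dx<\infty$. On the remaining half-space we have $r-|t|=s+|x|+x^3$, so by (25) it also contributes $O(s^{-q})$. This proves (24).

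*Step 2: stationary phase.* Use the coordinates $s=t-x^3$, $\xi=t+x^3$ and $x^1,x^2$. Every real null covector not proportional to $ds$ has the form
$$
k(p,v)=p\,\big(d\xi-2v_{(1)}dx^1-2v_{(2)}dx^2+|v|^2ds\big),\qquad p\ne0,\quad v=(v_{(1)},v_{(2)})\in\mathbb R^2 .
$$
It is future directed (has positive time component) when $p>0$. Let $\mathcal C$ be the set of configurations $k_j=k(p_j,v_j)$ with
$$
p_1,\dots,p_{n-1}>0,\qquad \sum_{j=1}^np_j=0,\qquad \sum_{j=1}^np_jv_j=0 .
$$
The two equations say that $K$ is a multiple of $ds$. We show that $\sigma(ik_1,\dots,ik_n)=0$ on $\mathcal C$.

Put $v=v_n$ and $w_j=v_j-v$ for $j<n$. On $\mathcal C$,
$$
\sum_{j<n}p_jw_j=0,\qquad \sum_{j\le n}p_j|v_j|^2=\sum_{j<n}p_j|w_j|^2 .
$$
The last form is positive definite. So we can choose linear coordinates $z\in\mathbb R^{2n-4}$ on the space of allowed $w$, smooth in $p=(p_1,\dots,p_{n-1})$, in which it equals $|z|^2$. Then $(p,v,z)$ are coordinates on $\mathcal C$, and $\tau(p,v,z):=\sigma(ik_1,\dots,ik_n)$ is a polynomial in $z$.

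Suppose that $\tau\not\equiv0$. Let $\tau_m$ be its lowest homogeneous part in $z$ that is not identically zero, of degree $m$. Choose $(p^*,v^*)$ with $\tau_m(p^*,v^*,\cdot)\ne0$, and put $p_n^*=-\sum_{j<n}p_j^*$. Take
$$
\phi_j(y)=\int e^{ik(p,v)_\mu y^\mu}\chi_j(p,v)\,dp\,dv,
$$
where $\chi_j\ge0$ is smooth, is positive at $(p_j^*,v^*)$, and is compactly supported in $\{p\,p_j^*>0\}$. These are free waves with Schwartz data.

The polynomial $\sigma(k)\,\overline{\sigma(-\bar k)}$ is silent by Lemma 2, and equals $|\sigma|^2$ at imaginary arguments. We apply (24) to it. Integration over $\xi,x^1,x^2$ imposes the two equations defining $\mathcal C$, so
$$
I(s)=\int_{\mathbb R^{2n-4}}e^{is|z|^2}a(z)\,dz,\qquad a(z)=\int|\tau|^2\prod_{j=1}^n\chi_j(p_j,v_j)\,\mathcal J(p)\,dp\,dv,
$$
with a smooth Jacobian factor $\mathcal J>0$. The function $a$ is smooth and compactly supported. Moreover $a=a_{2m}+O(|z|^{2m+1})$, where $a_{2m}$ is a nonzero, nonnegative homogeneous polynomial of degree $2m$. The stationary phase expansion is
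$$
I(s)\sim\Big(\frac{\pi i}s\Big)^{n-2}\sum_{j\ge0}\frac1{j!}\Big(\frac i{4s}\Big)^j\Delta^ja(0).
$$
Here $\Delta^ma(0)=\Delta^ma_{2m}$ is a positive multiple of the mean of $a_{2m}$ over the unit sphere. It is therefore nonzero, which contradicts (24). So $\tau\equiv0$.

*Step 3: complexification.* Let $k_1,\dots,k_{n-1},l$ be real future null covectors with $P$ timelike, and put
$$
k_n=-\frac{P\cdot P}{2P\cdot l}\,l .
$$
Then $K$ is future null, and it takes every null direction as $l$ varies. For generic $l$, none of the $k_j$ is proportional to $K$, so a spatial rotation moves the configuration into $\mathcal C$. By Step 2 and rotation invariance, $\sigma(ik_1,\dots,ik_n)=0$.

After multiplication by a power of $P\cdot l$, this is a polynomial identity in $k_1,\dots,k_{n-1},l$. By continuity it holds on the product of the real future cones. The real future cone is Zariski dense in the complex null cone, so the identity holds for all complex null covectors. Given a configuration as in the lemma, apply it to $-ik_1,\dots,-ik_{n-1}$ and $l=-ik_n$. ∎

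**Lemma 4.** *If $n\ge3$ and $\sigma$ is silent and affine in each $k_j$, then $\sigma=c\sum_{i\ne j}k_i\cdot k_j$ for a constant $c$.*

*Proof.* Write $\sigma=\sigma'+\sigma''\cdot k_n$, where $\sigma'$ and $\sigma''$ are affine in each of $k_1,\dots,k_{n-1}$. Take these covectors real and future null, with $P$ timelike. The real null covectors $k_n$ in the affine hyperplane $P\cdot P+2P\cdot k_n=0$ form a two-sphere which spans that hyperplane. By Lemma 3, $\sigma$ vanishes on the sphere, and hence on the hyperplane. So
$$
\sigma=c\,(P\cdot P+2P\cdot k_n),\qquad \sigma''=2cP,
$$
with $c$ depending on $k_1,\dots,k_{n-1}$. By continuity these relations hold on the whole product of future cones, where $P\ne0$.

Fix $k_2,\dots,k_{n-1}$, with sum $P'$, and write $\sigma''=a+\Lambda k_1$. Then
$$
(a+\Lambda k)\wedge(P'+k)=0\qquad\text{for all future null }k.
$$
Scaling $k$ separates the homogeneous parts. The quadratic part says that every null $k$ is an eigenvector of $\Lambda$, so $\Lambda$ is a scalar. The linear part then reads $(a-\Lambda P')\wedge k=0$, so $a=\Lambda P'$. Thus $2c=\Lambda$ does not depend on $k_1$. The same argument applies to $k_2,\dots,k_{n-1}$, so $c$ is constant.

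We have shown that $\sigma=c\sum_{i\ne j}k_i\cdot k_j$ on the product of future cones. Both sides are affine in each argument, and the cone affinely spans $\mathbb R^4$. Hence they agree everywhere. ∎
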